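# The Price of Anarchy of First-Price Auctions with Large Supply

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how fast pay-as-bid auctions become efficient as the supply $k$ grows, assuming only that valuations are independent and have finite means.

- For one good, with bidders who each demand at most $d$ units, the worst-case fraction of welfare lost in a Bayes–Nash equilibrium is $\Theta(d/k)$.
- For simultaneous auctions with $k$ copies of each item and XOS bidders, it is exactly $k^ke^{-k}/k!$, for every $k$.
- For arbitrary monotone valuations on $m$ items, it is $(1+o(1))\sqrt{2\ln m/k}$ when $m\to\infty$ and $\ln m=o(k)$.

All three guarantees are matched by explicit exact equilibria.

## 1. Introduction

The price of anarchy (PoA) is the infimum, over instances and Bayes–Nash equilibria, of expected equilibrium welfare divided by expected optimal welfare.

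### 1.1 Previous results

**One good.** The $k$-unit pay-as-bid auction has PoA at least $1-1/e$, by smoothness arguments [ST13, KMST13, HHT14]. For $k=1$, Hoy, Taggart and Wang [HTW18] improved this to $0.743$, and Jin and Lu [JL22] found the exact value $1-1/e^2$.

Swinkels [S99, S01] proved asymptotic efficiency of large auctions under regularity assumptions. Most recently, Hartline, Shah and vonAllmen [HSV26] studied unit-demand bidders whose values are uniformly bounded and satisfy a uniform density lower bound. They proved that efficiency tends to $1$ as $k\to\infty$. For $\epsilon$-equilibria they obtained $1-O(\epsilon\log(1/\epsilon))$ in the limit, and noted that Swinkels' method gives $1-O(\epsilon)$. They give no rate, and they ask whether such improvements extend to simultaneous auctions.

To my knowledge, no distribution-free bound above $1-1/e$ was known for any $k\ge2$.

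**Many goods.** With one copy of each item, simultaneous first-price auctions have PoA exactly $1-1/e$ for XOS bidders [ST13, CKST16]. For general valuations, their PoA tends to $0$ as the number of items grows [HKMN11].

Feldman et al. [FILRS16] proved a loss of $O(1/\sqrt n)$ for simultaneous *uniform-price* auctions with $n$ bidders and supply $\Omega(n)$. Their result assumes a fixed set of goods, values bounded above and away from zero, and randomly absent bidders.

### 1.2 Models

There are $n$ bidders with quasilinear utilities and independent private valuations of finite mean. Strategies may be mixed.

For a strategy profile, let $W$ be expected welfare, $\mathrm{OPT}$ expected optimal welfare, and $\mathrm{Rev}$ expected revenue. Let $U_i(v_i)$ be the supremum of the expected utility that type $v_i$ can obtain against the other bidders' strategies. The *total regret* $R\ge0$ is defined by

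$$W+R=\sum_i \mathbb E\,U_i(v_i)+\mathrm{Rev}. \tag{1}$$

In a Bayes–Nash equilibrium, $R=0$. We assume $R<\infty$ throughout.

**One good.** There are $k$ units, and $1\le d\le k$. Bidder $i$ has marginal values $v_{i1}\ge\dots\ge v_{id}\ge0$ and submits bids $b_{i1}\ge\dots\ge b_{id}\ge0$. The $k$ highest bids win and are paid.

To break ties, each bidder receives an independent real label $\theta_i$ with an atomless law. Ties go to the higher label and, within a bidder, to the lower index. This covers both uniformly random and fixed priority orders.

**Simultaneous auctions.** There are $m$ items with $k$ copies each. Valuations $v_i:2^{[m]}\to\mathbb R_{\ge0}$ are monotone, with $v_i(\emptyset)=0$. Each bidder places one nonnegative bid on each item. On each item, the $k$ highest bids win and are paid. Tie-breaking is arbitrary.

A valuation is *XOS* if it is a maximum of nonnegative additive functions. This class includes all monotone submodular valuations.

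### 1.3 Results

**Theorem 1 (one good).** *Every strategy profile satisfies*

$$\mathrm{OPT}-W\le \frac{16d}{k}\,\mathrm{OPT}+2R.$$

*If all marginal values are at most $H$, then also $\mathrm{OPT}-W\le 9dH+2R$.*

*Conversely, for all $k\ge2$ and $d\le k$, some instance has an exact equilibrium that loses at least a $d/(96k)$ fraction of $\mathrm{OPT}$. For $d=1$, the fraction can be taken to be $1/(16k)$. Hence $\mathrm{PoA}=1-\Theta(d/k)$.*

So the whole market loses only as much value as a constant number of bidders hold, even though demand near the clearing price can fluctuate by order $\sqrt{dk}$ units.

Put
$$\eta_k=1-\frac{k^ke^{-k}}{k!}\ \ge\ 1-\frac1{\sqrt{2\pi k}}.$$
This is the correlation gap of the rank-$k$ uniform matroid [Y11].

**Theorem 2 (XOS valuations).** *In simultaneous auctions with XOS bidders, every strategy profile satisfies $W\ge\eta_k\mathrm{OPT}-R$. For every $k$, the PoA over all $n$ and $m$ is exactly $\eta_k$. This remains true for complete information and partition-matroid rank valuations.*

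**Theorem 3 (arbitrary valuations).** *In simultaneous auctions with arbitrary monotone valuations, every strategy profile satisfies*

$$W\ge\left(1-\sqrt{\frac{2+2\ln(m+1)}{k}}\right)\mathrm{OPT}-R.$$

*If $m\to\infty$ and $\ln m=o(k)$, then $1-\mathrm{PoA}=(1+o(1))\sqrt{2\ln m/k}$.*

**Corollary 4.** *For one good and unit-demand bidders, $\mathrm{PoA}\ge\max\{\eta_k,\,1-16/k\}$. If every type has nonnegative expected utility and is within $\epsilon$ of a best response, then $W\ge\eta_k\mathrm{OPT}-k\epsilon$.*

The bound $\eta_k$ exceeds $1-1/e$ for every $k\ge2$, and exceeds the single-item value $1-1/e^2$ for every $k\ge9$. The assumptions of [HSV26] imply nonnegative utilities and $\mathrm{OPT}=\Omega(k)$. Corollary 4 therefore implies their welfare theorem, without the logarithmic factor.

Theorem 2 also shows that no argument preserved under simultaneous composition with XOS bidders can prove Theorem 1.

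## 2. One good: the welfare guarantee

The proof compares every bidder with an outsider who bids against an independent copy of the market. Summed over all bids, their winning probabilities differ by only $O(d)$. Bidders therefore face nearly the same tradeoff between price and winning probability, so bids that are out of order relative to values create regret. A maximal inequality then bounds the actual misallocation by this regret.

If $nd\le k$, all bids win and nothing is lost. Assume $nd>k$.

### 2.1 A common scale for all bids

Call $a=(i,l)$ a *slot*. It has value $v_a$, bid $b_a$ and *key* $\kappa_a=(b_a,\theta_i)$. Keys are ordered lexicographically. Let $P$ be the $(k-d+1)$-th highest key, counted with multiplicity, and define

$$F(\kappa)=\Pr[P\le\kappa],\qquad z_a=F(\kappa_a),\qquad Z=F(P).$$

The function $F$ is deterministic, so $z_a$ depends only on bidder $i$'s own data $(v_i,b_i,\theta_i)$. Let $x_a$ be the probability that $a$ wins, conditional on those data.

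The law of $P$ has no atoms. Thus $\mathbb E Z^j$ is the probability that $P$ is the largest of $j+1$ independent copies, which is $1/(j+1)$. Hence $Z$ is uniform on $[0,1]$.

By the definition of $P$:

$$\text{every losing slot has } z_a\le Z,\qquad\text{and at least } k-d+1 \text{ winning slots have } z_a\ge Z. \tag{2}$$

**Lemma 5.** *We have $z_a\le x_a$ for every slot, and $\mathbb E\sum_a(x_a-z_a)\le2d$.*

*Proof.* Let $T_{-i}(\kappa)$ count the slots of bidders other than $i$ whose keys exceed $\kappa$. The event $P\le\kappa$ says that at most $k-d$ keys exceed $\kappa$. Bidder $i$ contributes between $0$ and $d$ of these keys. So, for each fixed $\kappa$,

$$\Pr[T_{-i}(\kappa)\le k-2d]\ \le\ F(\kappa)\ \le\ \Pr[T_{-i}(\kappa)\le k-d].$$

Almost surely, slot $a=(i,l)$ has rank $T_{-i}(\kappa_a)+l$, and it wins exactly when this rank is at most $k$. The function $T_{-i}$ is independent of bidder $i$'s data. Therefore

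$$0\le x_a-z_a\le\Pr[\,k-2d<\operatorname{rank}(a)\le k\mid v_i,b_i,\theta_i\,].$$

At most $2d$ slots have ranks in this range. Sum over slots and take expectations. ∎

### 2.2 The incentive inequality

For $t\ge0$, let $N(t)$ count the slots with $v_a>t$. Put

$$\nu(t)=\mathbb EN(t),\qquad \mathrm{opt}(t)=\mathbb E\min\{k,N(t)\},\qquad w(t)=\mathbb E\sum_a\mathbf 1[v_a>t]\,x_a.$$

Then $\mathrm{OPT}=\int_0^\infty\mathrm{opt}(t)\,dt$ and $W=\int_0^\infty w(t)\,dt$. The *loss at level $t$* is
$$L(t)=\mathrm{opt}(t)-w(t)\ge0.$$

Let $F_0(b)$ be the probability that at most $k-d$ bids strictly exceed $b$. This function is nondecreasing and right-continuous, and $z_a\le F_0(b_a)$. Define

$$u(t)=\max_{b\ge0}\,(t-b)F_0(b).$$

The maximum is attained in $[0,t]$, by upper semicontinuity. The function $u$ is convex, with $u(0)=0$. Its right derivative $y(t)$ is nondecreasing and lies in $[0,1]$. Finally, set

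$$\Gamma(t)=y(t)\nu(t)+\mathbb E\sum_a\big(z_a-y(t)\big)^+-w(t).$$

**Lemma 6.** $\int_0^\infty\Gamma(t)\,dt\le R$.

*Proof.* We first bound utilities. Fix $v_i$, and choose $c_l\in[0,v_{il}]$ attaining $u(v_{il})$. Sort the $c_l$ in decreasing order. This preserves $c_l\le v_{il}$. By the rearrangement inequality, it does not decrease $\sum_l(v_{il}-c_l)F_0(c_l)$.

Suppose bidder $i$ bids $(c_l+\varepsilon)_l$. Her $l$-th bid wins whenever at most $k-d$ rival bids exceed $c_l$, which has probability at least $F_0(c_l)$. Letting $\varepsilon\downarrow0$ gives $U_i(v_i)\ge\sum_lu(v_{il})$. Hence

$$\sum_i\mathbb EU_i(v_i)\ge\int_0^\infty y(t)\nu(t)\,dt. \tag{3}$$

Next we bound revenue. For every $s\ge0$ we have $u(s)\ge(s-b_a)z_a$. This follows from $z_a\le F_0(b_a)$ when $s\ge b_a$, and from $u\ge0$ otherwise. Since $y$ is nondecreasing,

$$\int_0^\infty(z_a-y(t))^+dt=\sup_{s\ge0}\big(sz_a-u(s)\big)\le b_az_a\le b_ax_a. \tag{4}$$

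Also $\mathrm{Rev}=\mathbb E\sum_ab_ax_a$. Substitute (3) and (4) into (1). ∎

### 2.3 The loss at one level

**Lemma 7.** *For every $t$, we have $L(t)\le2\Gamma(t)+9d$.*

*Proof.* Fix $t$ and write $y=y(t)$. For $s\in[0,1]$, define

$$X(s)=\begin{cases}\#\{a: v_a>t,\ z_a\le s\},& s\le y,\\ \#\{a: v_a\le t,\ z_a\ge s\},& s>y,\end{cases}\qquad\qquad \bar X(s)=\mathbb EX(s).$$

*Step 1: the realized loss is at most $X(Z)+d$.* The realized loss at level $t$ is $\min\{k,N(t)\}$ minus the number of winning slots with $v_a>t$. It equals the smaller of two counts:

- the number of losing slots with $v_a>t$;
- the number of winning slots with $v_a\le t$.

By (2), the first count is at most $X(Z)$ when $Z\le y$. The second is at most $X(Z)+d$ when $Z>y$. Thus

$$L(t)\le\mathbb EX(Z)+d. \tag{5}$$

*Step 2: the mean of $\bar X(Z)$.* Since $Z$ is uniform,

$$\begin{aligned}\mathbb E\bar X(Z)=\int_0^1\bar X(s)\,ds&=\mathbb E\sum_a\Big(\mathbf 1[v_a>t](y-z_a)^++\mathbf 1[v_a\le t](z_a-y)^+\Big)\\&=\mathbb E\sum_a\Big(\mathbf 1[v_a>t](y-z_a)+(z_a-y)^+\Big)\\&=\Gamma(t)+\mathbb E\sum_a\mathbf 1[v_a>t](x_a-z_a).\end{aligned}$$

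By Lemma 5,

$$\mathbb E\bar X(Z)\le\Gamma(t)+2d. \tag{6}$$

*Step 3: removing the dependence between $X$ and $Z$.* We use an offset maximal inequality, a standard device for obtaining fast rates in statistics (see, for example, [LRS15]). Let
$$M=\sup_s\big(X(s)-2\bar X(s)\big).$$
We claim that $\mathbb EM\le4d$.

For fixed $s$, the variable $X(s)$ is a sum of independent $[0,d]$-valued terms, one per bidder. Since $e^x\le1+(e-1)x$ on $[0,1]$,

$$\mathbb E\,e^{X(s)/d}\le e^{(e-1)\bar X(s)/d}.$$

The process $X$ is nondecreasing on $[0,y]$ and nonincreasing on $(y,1]$. Split each of these two intervals into the sets
$$I_j=\{s:(j-1)d\le\bar X(s)<jd\},\qquad j\ge1.$$
On a nonempty $I_j$, the supremum of $X$ is an increasing limit along a deterministic sequence in $I_j$. Monotone convergence gives $\mathbb E\exp(\sup_{I_j}X/d)\le e^{(e-1)j}$. Consequently,

$$\mathbb E\,e^{M/d}\le2\sum_{j\ge1}e^{(e-1)j-2(j-1)}=\frac{2e^{e-1}}{1-e^{e-3}}<46<e^4.$$

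Jensen's inequality proves the claim.

Finally, $X(Z)\le2\bar X(Z)+M$ in every realization. Together with (5) and (6), this gives
$$L(t)\le2(\Gamma(t)+2d)+4d+d.\qquad∎$$

**The additive bound in Theorem 1.** Suppose all values are at most $H$. For $t\ge H$ we have $w(t)=L(t)=0$ and $\Gamma(t)\ge0$. Integrating Lemma 7 over $[0,H]$ and applying Lemma 6 gives $\mathrm{OPT}-W\le9dH+2R$.

### 2.4 Unbounded values

The multiplicative bound is trivial for $k<16d$, so assume $k\ge16d$. By Lemma 6, it suffices to show that, for every $t$,

$$L(t)\le2\Gamma(t)+\frac{16d}{k}\,\mathrm{opt}(t). \tag{7}$$

We will use twice that a sum of independent $[0,d]$-valued variables has variance at most $d$ times its mean.

First, we claim that

$$\mathrm{opt}(t)\ge\tfrac{15}{16}\,\nu',\qquad\text{where }\nu'=\min\{\nu(t),\,3k/5\}. \tag{8}$$

Choose $c\in[0,1]$ so that $N'=cN(t)$ has mean $\nu'$. Then $\operatorname{Var}N'\le d\nu'$. For $\alpha>0$ we have $(x-\alpha)^+\le x^2/(4\alpha)$, and therefore

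$$\mathrm{opt}(t)\ge\nu'-\mathbb E(N'-k)^+\ge\nu'-\frac{d\nu'}{4(k-\nu')}\ge\nu'\Big(1-\frac{5d}{8k}\Big).$$

This proves (8).

**Case 1: $\nu(t)\ge3k/5$.** By (8), $\mathrm{opt}(t)\ge9k/16$. So Lemma 7 gives (7).

**Case 2: $\nu(t)<3k/5$.** Put $\delta=6d/k$ and $Q=\#\{a:z_a\ge1-\delta\}$. By (2),
$$\Pr[Q>k-d]\ge\Pr[Z\ge1-\delta]=\delta.$$
If $\mathbb EQ\le3k/5$, then $k-d-\mathbb EQ\ge k/3$, and Chebyshev's inequality would give

$$\Pr[Q>k-d]\le\frac{3dk/5}{(k/3)^2}<\delta.$$

Hence $\mathbb EQ>3k/5>\nu(t)$. It follows that

$$\mathbb E\sum_a(z_a-y(t))^+\ge(1-\delta-y(t))^+\,\mathbb EQ\ge(1-\delta-y(t))\,\nu(t).$$

Since $\mathrm{opt}(t)\le\nu(t)$, we obtain
$$\Gamma(t)\ge(1-\delta)\nu(t)-w(t)\ge L(t)-\delta\nu(t).$$
Using $L(t)\ge0$ and (8),

$$L(t)\le2L(t)\le2\Gamma(t)+\frac{12d}{k}\nu(t)\le2\Gamma(t)+\frac{16d}{k}\mathrm{opt}(t).$$

This proves (7), and with it the guarantee in Theorem 1. ∎

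## 3. One good: a matching equilibrium

Let $k\ge2$ and $D=\max\{1,\lfloor d/2\rfloor\}$. Write $k=KD+\rho$ with $0\le\rho<D$. Then $K\ge2$, $D+\rho\le d$ and $D\ge d/3$. Put

$$\gamma=\rho/D,\qquad\lambda=\frac1{4(1+\gamma)}.$$

For unit demand, these parameters are $D=1$, $K=k$, $\rho=0$ and $\lambda=1/4$.

**The instance.** There are $K$ *strong* bidders, each with value $1$ for each of $D$ units. There is also one *weak* bidder. With probability $\lambda$ she is *active*, and has value $1/2$ for each of $D+\rho$ units. All other marginal values are $0$.

**The strategies.** For $0\le b<\lambda$, define

$$g(b)=\frac{\lambda-b}{1-b},\qquad h(b)=\frac{(1+\gamma)(\lambda-b)}{1/2-b},$$

$$q_0=\min\big\{\lambda,\ g^{1/K}(g/h)^{(K-1)/K}\big\},\qquad q_1=\max\big\{(g/\lambda)^{1/(K-1)},\ h^{1/K}\big\}.$$

The functions $g$, $h$ and $g/h$ are decreasing, with $g(0)=\lambda$ and $h(0)=1/2$. So $q_0$ and $q_1$ are continuous and nonincreasing, start at $\lambda$ and $1$ respectively, and tend to $0$ as $b\uparrow\lambda$. By construction,

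$$q_1^{K-1}q_0=g,\qquad q_1^K\ge h,\qquad q_1^K=h\ \text{ wherever }q_0<\lambda. \tag{9}$$

Each bidder bids one common amount on all her positive-value units, and $0$ on the rest. A strong bidder's amount exceeds $b$ with probability $q_1(b)$. The active weak bidder's amount exceeds $b$ with probability $q_0(b)/\lambda$. These laws are atomless.

**Equilibrium.** Positive bids on zero-value units never help, so we consider only the other units. In the formulas below, the winning probability at $b=0$ is an upper bound, which suffices.

A strong bidder's bid $b<\lambda$ on any of her $D$ units loses exactly when all her rivals bid above $b$. By (9), that unit earns
$$(1-b)(1-g(b))=1-\lambda.$$
Bids of at least $\lambda$ earn no more. Her strategy is therefore optimal.

The active weak bidder's first $\rho$ units win at any positive bid. Each of her next $D$ units wins at bid $b$ with probability $1-q_1(b)^K$, where $q_1=0$ on $[\lambda,\infty)$. Her bids must be nonincreasing, so her utility is at most

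$$\frac\rho2+\sum_{l=\rho+1}^{\rho+D}\Big[(1/2-b_l)\big(1-q_1(b_l)^K\big)-\gamma b_l\Big],$$

with equality for a common positive bid. For $b<\lambda$,
$$(1/2-b)(1-h(b))-\gamma b=1/4.$$
By (9), each bracket is at most $1/4$ when $b_l<\lambda$. The same bound is immediate when $b_l\ge\lambda$. Her prescribed bid almost surely satisfies $q_0(b)<\lambda$, and so attains equality. The profile is an equilibrium.

**The loss.** Each bracket equals $1/4$, so the active weak bidder outbids some strong bidder with probability at least $1/2$. When she does, welfare falls short of the optimum by $D/2$. Thus

$$\mathrm{OPT}-W\ge\frac{\lambda D}4=\frac{D}{16(1+\gamma)}.$$

This is at least $d/96$, and equals $1/16$ when $d=1$. Since $\mathrm{OPT}\le k$, Theorem 1 is proved. ∎

## 4. Simultaneous auctions: the welfare guarantees

Let $\Pi_\mu$ be a Poisson variable with mean $\mu$, and put

$$f(\mu)=\Pr[\Pi_\mu<k],\qquad G(\mu)=\mathbb E\min\{k,\Pi_\mu\}=\int_0^\mu f(s)\,ds.$$

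The function $f$ decreases strictly from $1$ to $0$. Moreover, $G(\infty)=k$ and $G(k)=k\eta_k$.

### 4.1 A revenue inequality

Poisson comparisons of the following kind appear in the posted-price analyses of Chawla, Devanur and Lykouris [CDL20] and Arnosti and Ma [AM23]. We include a short proof.

**Lemma 8.** *Let $T$ be a finite sum of independent Bernoulli variables. If $\Pr[T<k]=f(\mu)$, where $\mu\in[0,\infty]$, then $\mathbb E\min\{k,T\}\ge G(\mu)$.*

*Proof.* The cases $\mu=0$ and $\mu=\infty$ are immediate. Assume $0<\mu<\infty$.

The generating polynomial of $T$ has only real roots. By Newton's inequalities, $j!\Pr[T=j]$ is log-concave in $j$, and its support is an interval. The same holds for the ratio $\Pr[T=j]/\Pr[\Pi_\mu=j]$. Hence

$$J=\{j:\Pr[T=j]>\Pr[\Pi_\mu=j]\}$$

is an interval.

Let $\Delta(j)=\Pr[T\le j]-\Pr[\Pi_\mu\le j]$, so that $\Delta(k-1)=0$. Suppose $\Delta(j)>0$ for some $j<k-1$. Then $J$ contains an index at most $j$, and omits an index in $(j,k-1]$. So $J$ contains no index at least $k$. Since $T$ has finite support, this forces $\Pr[T\ge k]<\Pr[\Pi_\mu\ge k]$, a contradiction.

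Thus $\Pr[T>j]\ge\Pr[\Pi_\mu>j]$ for $0\le j<k$. Sum over these $j$. ∎

Fix a strategy profile. For item $j$, let $\mathrm{Rev}_j$ be its expected revenue, and let $T_j(b)$ count the bids on it that exceed $b$. Put $F_j(b)=\Pr[T_j(b)<k]$. For $\mu>0$, define

$$p_j(\mu)=\min\{b\ge0:F_j(b)\ge f(\mu)\}.$$

A bidder who deviates to any bid above $p_j(\mu)$ wins item $j$ with probability at least $f(\mu)$.

**Lemma 9.** $\mathrm{Rev}_j\ge\int_0^\infty p_j(\mu)f(\mu)\,d\mu$.

*Proof.* Define $\mu_b\in[0,\infty]$ by $f(\mu_b)=F_j(b)$. Then $p_j(\mu)>b$ exactly when $\mu<\mu_b$. Different bidders' bids are independent, so Lemma 8 gives

$$\mathrm{Rev}_j=\int_0^\infty\mathbb E\min\{k,T_j(b)\}\,db\ \ge\int_0^\infty\!\!\int_0^{\mu_b}f(\mu)\,d\mu\,db=\int_0^\infty p_j(\mu)f(\mu)\,d\mu.\qquad∎$$

### 4.2 Deviations

For each valuation class, we will find $\alpha$ such that, for all bidders $i$, types $v_i$ and sets $S$,

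$$U_i(v_i)\ge\alpha\,v_i(S)-\frac1k\sum_{j\in S}\mathrm{Rev}_j. \tag{10}$$

This is enough. For each valuation profile, sum (10) over the bundles of an optimal allocation. Each item occurs at most $k$ times. Taking expectations and using (1) gives $W\ge\alpha\,\mathrm{OPT}-R$.

As in [FFGL13], the deviations are built from the price distributions. Below, "bid $p$" means bid $p+\varepsilon$ and let $\varepsilon\downarrow0$. All unspecified bids are $0$.

**XOS valuations.** Choose nonnegative weights $(a_j)_{j\in S}$ with $\sum_{j\in S}a_j=v_i(S)$ and $\sum_{j\in S'}a_j\le v_i(S')$ for every $S'\subseteq S$. Bid $p_j(\mu)$ on each $j\in S$ with $p_j(\mu)<a_j$. This gives

$$U_i(v_i)\ge\sum_{j\in S}\big(a_j-p_j(\mu)\big)^+f(\mu)\ge f(\mu)\,v_i(S)-\sum_{j\in S}p_j(\mu)f(\mu).$$

Average over $\mu$ uniform on $(0,k)$ and apply Lemma 9. We obtain (10) with $\alpha=G(k)/k=\eta_k$. This is the guarantee in Theorem 2.

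**Proof of Corollary 4.** The first statement combines Theorem 1 with the case $m=1$ of the guarantee just proved. For the second, apply (10) only to the at most $k$ bidders served in the optimum. Each earns at least $U_i(v_i)-\epsilon$, and all other bidders earn at least $0$. Take expectations and add the revenue. ∎

**Arbitrary valuations.** Bid $p_j(\mu)$ on every $j\in S$. By the union bound,

$$U_i(v_i)\ge\big(1-m(1-f(\mu))\big)^+v_i(S)-\sum_{j\in S}p_j(\mu).$$

Average over $\mu$ with density $f(\mu)/k$ on $(0,\infty)$. Lemma 9 gives (10) with

$$\alpha=\frac1k\int_0^\infty f\,\big(1-m(1-f)\big)^+d\mu\ \ge\ 1-\frac1k\int_0^k\min\{1,(m+1)(1-f)\}\,d\mu.$$

For $0\le s\le k$, the Poisson Chernoff bound gives
$$1-f(k-s)\le e^s(1-s/k)^k\le e^{-s^2/(2k)}.$$
Let $Y\ge0$ have tail $\Pr[Y>s]=\min\{1,(m+1)e^{-s^2/(2k)}\}$. Then $\mathbb EY^2=2k(1+\ln(m+1))$, and

$$1-\alpha\le\frac{\mathbb EY}{k}\le\frac{\sqrt{\mathbb EY^2}}{k}=\sqrt{\frac{2+2\ln(m+1)}k}.$$

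This is the guarantee in Theorem 3. ∎

## 5. Simultaneous auctions: matching equilibria

Both constructions use integers $q\ge2$ and $n>k$, and the function

$$B(s)=\Pr[\mathrm{Bin}(n-1,s/q)<k],\qquad 0\le s\le1.$$

It is continuous, positive and strictly decreasing, with $B(0)=1$.

In each construction, bidder $i$ has a random target set that contains any given item with probability $1/q$. She independently draws $s_i$ uniformly from $[0,1]$. She bids $\xi(s_i)$ on her target set and $0$ elsewhere. The function $\xi$ is continuous and strictly decreasing, with $\xi(1)=0$.

Against such rivals, a bid $\xi(s)$ wins a given item with probability $B(s)$ when $s<1$. A zero bid wins with probability at most $B(1)$. Bids above $\xi(0)$ are never useful, since $\xi(0)$ already wins almost surely.

### 5.1 Tightness in Theorem 2

We extend the single-copy grid construction of [CKST16].

Let $n=kq$, and let the items be the points of $[q]^n$. An *$i$-line* is a set of $q$ points that agree outside coordinate $i$. Let $v_i(S)$ be the number of $i$-lines that meet $S$. This is a partition-matroid rank function.

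**The optimum.** Give item $x$ to the $k$ bidders $i$ with $i\equiv\sum_lx_l\pmod q$. Every bidder receives one item on each of her lines. Hence $\mathrm{OPT}=kq^n$.

**The equilibrium.** Bidder $i$ targets $\{x:x_i=c_i\}$, with $c_i$ uniform in $[q]$. Set
$$\xi(s)=1-B(1)/B(s).$$

Her utility is additive over her lines. Each rival bids the same amount on all items of an $i$-line. Suppose her highest bid on such a line is $\xi(s)$. She can win an item of the line only if fewer than $k$ rivals bid above $\xi(s)$ there, which has probability $B(s)$. Her expected payment on the line is at least $\xi(s)B(s)$.

Her utility from the line is therefore at most $(1-\xi(s))B(s)=B(1)$. The prescribed strategy attains this on every line, so the profile is an equilibrium.

**Its welfare.** If one of her zero bids on a line wins, then her positive bid on that line also wins. So welfare equals the number of winning positive bids. As $q\to\infty$,

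$$\frac W{\mathrm{OPT}}=\frac{\mathbb E\min\{k,\mathrm{Bin}(kq,1/q)\}}k\longrightarrow\frac{G(k)}k=\eta_k.$$

This completes the proof of Theorem 2. ∎

### 5.2 Tightness in Theorem 3

Let the items be $[r]\times[q]$. Bidder $i$ has an independent uniform type $\sigma_i\in[q]^r$, and targets the bundle $\{(a,\sigma_i(a)):a\in[r]\}$. Her value is $1$ if she receives this whole bundle, and $0$ otherwise.

Let $J_s\sim\mathrm{Bin}(n-1,s)$ count her rivals $i'$ with $s_{i'}<s$. Define

$$\pi(j)=\Pr[\mathrm{Bin}(j,1/q)<k],\qquad A(s)=\mathbb E\,\pi(J_s)^r,\qquad \xi(s)=\frac{A(s)-A(1)}{rB(s)}.$$

Note that $B(s)=\mathbb E\,\pi(J_s)$.

**The function $\xi$ is strictly decreasing.** For $0<s<1$, the ratio $A(s)/B(s)$ is the mean of the nonincreasing function $\pi(j)^{r-1}$ under weights proportional to
$$\binom{n-1}j\pi(j)\Big(\frac s{1-s}\Big)^j.$$
Its derivative with respect to $\ln(s/(1-s))$ is the covariance of $j$ and $\pi(j)^{r-1}$, which is nonpositive. The remaining term $-A(1)/B(s)$ is strictly decreasing, because $A(1)>0$.

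**The equilibrium.** Bids outside the target bundle never help. Suppose a bidder bids $\xi(t_1),\dots,\xi(t_r)$ on her $r$ items. Conditional on the rivals' draws $s_{i'}$, the competing bids on these items are independent. By the AM–GM inequality, she wins them all with probability at most

$$\mathbb E\prod_{a=1}^r\pi(J_{t_a})\le\frac1r\sum_{a=1}^rA(t_a).$$

Her expected payment is
$$\sum_a\xi(t_a)B(t_a)=\frac1r\sum_aA(t_a)-A(1).$$
Her utility is thus at most $A(1)$, with equality when $t_1=\dots=t_r<1$. The profile is an equilibrium.

**Its welfare.** The bidder with the $(j+1)$-th smallest $s_i$ wins her bundle with probability $\pi(j)^r$. So, for every $n$,

$$W\le\sum_{j\ge0}\pi(j)^r.$$

As $n\to\infty$, with probability tending to $1$ there are at least $k$ bidders of each of the $q$ constant types. We can then serve $qk$ bidders. Therefore

$$\mathrm{PoA}\le\frac1{qk}\sum_{j\ge0}\pi(j)^r. \tag{11}$$

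**Asymptotics.** Let $m\to\infty$ with $\ln m=o(k)$. Take $q=\lceil\ln m\rceil$ and $r=\lfloor m/q\rfloor$, and make the remaining items worthless. Then $\ln r\sim\ln m$. Fix $c\in(0,1)$, and put

$$x=c\sqrt{2\ln r},\qquad j_0=\big\lceil q(k-x\sqrt k)\big\rceil.$$

We use Kolmogorov's exponential bounds [K29] in the following form. Let $S$ be a sum of independent $[0,1]$-valued variables, with variance $\sigma^2$. If $x\to\infty$ and $x/\sigma\to0$, then
$$\ln\Pr[S-\mathbb ES\ge x\sigma]=-(1+o(1))\,x^2/2.$$

The variable $\mathrm{Bin}(j_0,1/q)$ has mean $k-x\sqrt k+O(1)$ and variance $(1+o(1))k$. Hence $1-\pi(j_0)=r^{-c^2+o(1)}$, and so $\pi(j_0)^{r-1}\to0$.

Let $\tau$ be the time of the $k$-th success in independent trials with success probability $1/q$. Then $\pi(j)=\Pr[\tau>j]$, $\mathbb E\tau=qk$ and $\operatorname{Var}\tau\le q^2k$. Thus

$$\sum_{j\ge0}\pi(j)^r\le j_0+\pi(j_0)^{r-1}\,\mathbb E(\tau-j_0)^+\le j_0+o(1)\,q\sqrt k\,(x+1).$$

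By (11), $1-\mathrm{PoA}\ge(1-o(1))\,x/\sqrt k$. Since $c<1$ was arbitrary, this matches the guarantee of Section 4 and completes the proof of Theorem 3. ∎

## 6. Remarks

**Random supply.** The additive bound $9dH+2R$ also holds when the supply is random in $\{d,\dots,nd\}$, independent of everything else, and unobserved when bidding. Sections 2.1–2.3 apply verbatim with $k$ read as the realized supply.

**All-pay auctions.** Both guarantees in Theorem 1 also hold when all bids are paid. Only Lemma 6 uses the payment rule. Replace $u$ by $u(t)=\max_b\,(tF_0(b)-b)$. The same deviation proves (3), and the integral in (4) is at most $b_a$.

**Independence is needed.** The single-item example of Syrgkanis [Sy14] can be replicated for every $k$. Let $k+1$ bidders share a value $V$, with $\Pr[V\le b]=1/(e(1-b))$ on $[0,1-1/e]$, and let them bid $V$. Let $k$ further bidders have value $1$, bid $0$, and win ties. No bidder in the first group can earn positive utility, and no bidder in the second can earn more than $1/e$. This is an equilibrium, and its welfare is $(1-1/e)\mathrm{OPT}$.

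**What remains open.** The constants in Theorem 1 are not optimized. The exact one-good PoA for a fixed $k\ge2$ is not determined here.

## References

- [AM23] N. Arnosti and W. Ma. Tight guarantees for static threshold policies in the prophet secretary problem. *Operations Research*, 2023.
- [CDL20] S. Chawla, N. Devanur and T. Lykouris. Static pricing for multi-unit prophet inequalities. arXiv:2007.07990.
- [CKST16] G. Christodoulou, A. Kovács, A. Sgouritsa and B. Tang. Tight bounds for the price of anarchy of simultaneous first-price auctions. *ACM TEAC*, 2016. arXiv:1312.2371.
- [FFGL13] M. Feldman, H. Fu, N. Gravin and B. Lucier. Simultaneous auctions are (almost) efficient. STOC 2013.
- [FILRS16] M. Feldman, N. Immorlica, B. Lucier, T. Roughgarden and V. Syrgkanis. The price of anarchy in large games. STOC 2016. arXiv:1503.04755.
- [HHT14] J. Hartline, D. Hoy and S. Taggart. Price of anarchy for auction revenue. EC 2014.
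- [HKMN11] A. Hassidim, H. Kaplan, Y. Mansour and N. Nisan. Non-price equilibria in markets of discrete goods. EC 2011.
- [HSV26] J. Hartline, A. Shah and M. vonAllmen. Robust analysis of first-price auctions with large supply. arXiv:2611.10294.
- [HTW18] D. Hoy, S. Taggart and Z. Wang. A tighter welfare guarantee for first-price auctions. STOC 2018.
- [JL22] Y. Jin and P. Lu. First price auction is $1-1/e^2$ efficient. FOCS 2022. arXiv:2207.01761.
- [K29] A. Kolmogorov. Über das Gesetz des iterierten Logarithmus. *Mathematische Annalen*, 1929.
- [KMST13] B. de Keijzer, E. Markakis, G. Schäfer and O. Telelis. On the inefficiency of standard multi-unit auctions. ESA 2013. arXiv:1303.1646.
- [LRS15] T. Liang, A. Rakhlin and K. Sridharan. Learning with square loss: localization through offset Rademacher complexity. COLT 2015.
- [S99] J. Swinkels. Asymptotic efficiency for discriminatory private value auctions. *Review of Economic Studies*, 1999.
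- [S01] J. Swinkels. Efficiency of large private value auctions. *Econometrica*, 2001.
- [ST13] V. Syrgkanis and É. Tardos. Composable and efficient mechanisms. STOC 2013.
- [Sy14] V. Syrgkanis. *Efficiency of Mechanisms in Complex Markets*. PhD thesis, Cornell University, 2014.
- [Y11] Q. Yan. Mechanism design via correlation gap. SODA 2011.
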